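\documentclass[11pt]{amsart}
\usepackage{amssymb,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Zz}{\mathbf{Z}}
\newcommand{\Rr}{\mathbf{R}}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}

\begin{document}
\title{Cubic discriminants in large arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the discriminants of cubic orders have exponent of distribution $2/5+1/500$ in the invertible classes modulo a prime. This passes the exponent $2/5$ given by Poisson summation and Deligne's bound. For the Davenport--Heilbronn theorems on cubic fields and on $3$-torsion in class groups we reach $1/3+1/138$. The main tool is an estimate for trace functions modulo $p$ summed over cubic discriminants as small as $p^{6/5+\eps}$.
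\end{abstract}
\maketitle

\section{Introduction}

Let $p\geq5$ be a prime, let $t$ be invertible modulo $p$, and put $C^+=1$, $C^-=3$. Taniguchi and Thorne \cite{TT} counted the cubic fields $F$ with
\[
0<\pm\operatorname{Disc}F\leq X,\qquad \operatorname{Disc}F\equiv t \pmod p .
\]
Their formula, which also covers composite moduli, has two main terms and an error $O(X^{7/9+\eps}p^{8/9})$. It gives equidistribution for $p\leq X^{2/17-\eps}$. Uniformity in the modulus had been studied earlier by Belabas and Fouvry \cite{BF1,BF2} and by Fouvry and Katz \cite{FK}, with applications to the $3$-ranks of class groups. These works use the absolute values of a finite Fourier transform on the space of binary cubic forms. Bhargava, Taniguchi and Thorne \cite[\S1]{BTT} name arithmetic progressions, and the use of sign changes in such transforms, among the directions that remain to be developed.

The limit of absolute values is clearest for orders. Let $h(n)$ be the number of isomorphism classes of orders of discriminant $n$ in cubic fields. Up to reducible rings and automorphisms, these are the coefficients of Shintani's zeta functions \cite{Sh}, whose functional equation has degree $4$. Even with square-root cancellation in the complete exponential sums, the error in a progression is $p^{3/2}$, against a main term $X/p$. This restricts $p$ to $X^{2/5-\eps}$, which is the standard level of distribution in degree $4$ in the sense of \cite{KLM}. That level is exceeded in \cite{KLM} for Rankin--Selberg coefficients, by factoring their Dirichlet series. No such factorization is known for $h(n)$. We nevertheless go past $2/5$.

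\begin{theorem}\label{orders}
For every $\theta<\frac25+\frac1{500}$ there is $\delta>0$ such that, uniformly for primes $5\leq p\leq X^\theta$ and $t\in\Fp^\times$,
\[
\sum_{\substack{0<\pm n\leq X\\ n\equiv t\ (p)}}h(n)=\frac{C^\pm\pi^2}{72}\Bigl(1-\frac1{p^2}\Bigr)\frac Xp+O\Bigl(\frac{X^{1-\delta}}p\Bigr).
\]
\end{theorem}

For a fundamental discriminant $D$, let $h_3(D)$ be the order of the $3$-torsion subgroup of the class group of $\mathbf Q(\sqrt D)$.

\begin{theorem}\label{fields}
For every $\theta<\frac13+\frac1{138}$ there is $\delta>0$ such that, uniformly for primes $5\leq p\leq X^\theta$ and $t\in\Fp^\times$,
\begin{align*}
\sum_{\substack{0<\pm\operatorname{Disc}F\leq X\\ \operatorname{Disc}F\equiv t\ (p)}}1&=\frac{C^\pm}{12\zeta(3)(1-p^{-3})}\,\frac Xp+O\Bigl(\frac{X^{1-\delta}}p\Bigr),\\
\sum_{\substack{0<\pm D\leq X\\ D\equiv t\ (p)}}h_3(D)&=\frac{3+C^\pm}{\pi^2(1-p^{-2})}\,\frac Xp+O\Bigl(\frac{X^{1-\delta}}p\Bigr).
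\end{align*}
Here $F$ runs over cubic fields up to isomorphism, and $D$ over fundamental discriminants.
\end{theorem}

Behind both theorems is a bound that holds for many trace functions. Let $\mc F$ be an $\ell$-adic sheaf, lisse and pure of weight $0$ on a dense open subset of $\mathbf A^1_{\Fp}$, and extended by zero. We call $\mc F$ \emph{admissible} if
\begin{itemize}
\item it is geometrically irreducible of rank at least $2$, and
\item its geometric monodromy group is connected, with simple Lie algebra.
\end{itemize}
Its conductor $C(\mc F)$ is the sum of the rank, the number of omitted points and the Swan conductors. Hyper-Kloosterman sheaves of rank at least $2$ are admissible.

\begin{theorem}\label{twists}
Let $K$ be the trace function of an admissible sheaf $\mc F$, let $W\in C_c^\infty(0,\infty)$, and let $r\geq2$ be an integer. For $1\leq Y\leq p^2$,
\[
\sum_n h(n)K(n)W\Bigl(\frac{\pm n}Y\Bigr)\ll p^\eps Y\Bigl(\frac{p^{3/2+1/(2r)}}{Y^{5/4}}\Bigr)^{1/(6r)},
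\]
with a constant depending on $\eps,r,W$ and $C(\mc F)$. In particular there is a power saving for $Y\geq p^{6/5+\eps}$.
\end{theorem}

\begin{remark}
(1) The gap between the two exponents comes from the sieve for maximal orders, and we do not close it unconditionally. If $h_3(D)\ll|D|^\eps$, then Theorem \ref{fields} holds for all $\theta<2/5+1/500$; see \S\ref{conditional}. Without cancellation between the Fourier coefficients, our sieve stops at $1/3$.

(2) The level $1/2$ obtained in \cite{BTT} concerns the class $0$, on average over the modulus. There the Fourier transform is generically of size $p^{-3}$, whereas for an invertible class it is of size $p^{-5/2}$.

(3) For multiplicative characters at suitable forms in four variables, Pierce and Xu \cite{PX} obtain cancellation in boxes of side $p^{2/5+\eps}$. Here the side is $p^{3/8}$, and the function is not multiplicative.
\end{remark}

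\subsection{Outline of the argument}
Take $X=p^{5/2}$ and ignore the cusp of the fundamental domain. We must count binary cubic forms with coefficients of size $p^{5/8}$ and discriminant $\Delta\equiv t$. After Poisson summation, it suffices to save a power of $p$ in
\[
\sum_{a,b,c,d\ll S}K(\Delta(a,b,c,d)),\qquad S=p^{3/8},
\]
where $K$ is a generalized Kloosterman sum of rank $4$.

We replace $d$ by $d+jx$ with $x\leq L$ and $j\leq S/L$. This is the shift of Vinogradov, Burgess and Karatsuba, applied to trace functions in \cite{FI,FKMS}. Although $\Delta$ has degree $4$, it is only quadratic in $d$. So the five variables $a,b,c,d,j$ enter only through the three coefficients of
\[
Q(x)=\Delta(a,b,c,d+jx)\bmod p .
\]
The syzygy of a cubic form shows that $Q$ almost determines all five. We therefore obtain about $p^{15/8}/L$ different quadratics. On the other hand, the sum $\sum_{x\leq L}K(Q(x))$ cancels for all but about $p^{3/2}$ quadratics $Q$. This last fact is proved in \S\ref{geometry}, by Xu's method of moments \cite{Xu} in the form developed by Fouvry, Kowalski, Michel and Sawin \cite{FKMS}.

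\section{Background on binary cubic forms}

We write $e(x)=e^{2\pi ix}$, and fix the sign $\pm$.

\subsection{Forms and orders}
Let $V$ be the space of forms $f=au^3+bu^2v+cuv^2+dv^3$. The discriminant satisfies
\begin{equation}\label{syzygy}
27a^2\Delta(f)=4P^3-U^2,\qquad P=b^2-3ac,\quad U=2b^3-9abc+27a^2d .
\end{equation}
The pairing $[f,f']=da'-cb'/3+bc'/3-ad'$ is $\SL_2$-invariant. The lattice $V^*_\Zz$ dual to $V_\Zz$ consists of the integral forms with $3\mid b$ and $3\mid c$.

The following classical results can be found in \cite{BST}. Orders in cubic fields correspond to $\GL_2(\Zz)$-classes of irreducible forms, with the same discriminant. Each such class splits into two $\SL_2(\Zz)$-classes. Davenport proved that
\begin{equation}\label{davenport}
\sum_{0<\pm n\leq Y}h(n)\sim c^\pm Y,\qquad c^\pm=C^\pm\pi^2/72 .
\end{equation}
For fundamental $D$ one has $h_3(D)=1+2h(D)$.

The stabilizer of an irreducible form has order $1$ or $3$. The forms fixed by an element of order $3$ make up a lattice of rank $2$, on which $\Delta$ is the square of a definite quadratic form. Hence only $O(Y^{1/2})$ classes with $|\Delta|\leq Y$ have a non-trivial stabilizer.

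\subsection{Averaging over a fundamental domain}
We use Bhargava's averaging method with a smooth weight. The group $\SL_2(\Rr)$ acts transitively, with finite stabilizers, on each non-zero level set of $\Delta$. Choose a smooth $\Psi_0\geq0$ on $\{\pm\Delta>0\}$, invariant under positive scalars and compactly supported modulo them, such that $\int_{\SL_2(\Rr)}\Psi_0(g^{-1}f)\,dg=1/2$. For $W\in C_c^\infty(0,\infty)$ put
\[
\Psi(f)=\Psi_0(f)W(\pm\Delta(f)),\qquad R=Y^{1/4}.
\]
If $\xi$ is a bounded $\GL_2(\Zz)$-invariant function, unfolding gives
\begin{equation}\label{unfold}
\sum_{\substack{f\in\GL_2(\Zz)\backslash V_\Zz\\ \text{irreducible}}}\xi(f)W\Bigl(\frac{\pm\Delta(f)}Y\Bigr)
=\int_{\mathfrak F}\ \sum_{\substack{f\in V_\Zz\\ \text{irreducible}}}\xi(f)\Psi\Bigl(\frac{g^{-1}f}R\Bigr)dg+O(Y^{1/2}),
\end{equation}
where $\mathfrak F$ is the usual fundamental domain for $\SL_2(\Zz)\backslash\SL_2(\Rr)$.

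Each $g\in\mathfrak F$ is $\operatorname{diag}(T^{-1},T)$ times an element of a fixed compact set, with $T\geq1$. The measure induced on $T$ is $\ll T^{-3}dT$. The inner sum is supported on
\begin{equation}\label{primal}
a\ll RT^{-3},\quad b\ll RT^{-1},\quad c\ll RT,\quad d\ll RT^3 .
\end{equation}
Irreducible forms have $a\neq0$, so only $T\ll R^{1/3}$ contributes.

\section{Passing to the dual sum}

For an integer $r\geq2$ define
\begin{align*}
\eta_r(S)&=\min\Bigl\{1,\ \Bigl(\frac{p^{3/2+1/(2r)}(1+S^2/p)^2}{S^5}\Bigr)^{1/(6r)}\Bigr\},\\
E_r(Y)&=p^{3/2}\eta_r(pY^{-1/4})+p^{1/2}Y^{1/3}+Y^{5/6}p^{-1}.
\end{align*}
The function $\eta_r(S)$ is non-increasing, while $S^{5/(6r)}\eta_r(S)$ is non-decreasing. Thus $E_r$ is increasing. Also $E_r(Y)\gg p$ for $Y\geq1$.

Let $p\nmid m$, and let $\varphi:V_\Zz/mV_\Zz\to[0,1]$ be $\GL_2(\Zz)$-invariant, with mean $\langle\varphi\rangle$. Write $N_\varphi(Y;t)$ for the sum of $\varphi$ over the classes of irreducible forms with $0<\pm\Delta\leq Y$ and $\Delta\equiv t\pmod p$. The next statement is proved in \S\S3--6.

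\begin{proposition}\label{count}
There is an absolute constant $A$ such that, for $Y\geq p$ and $Z\geq m$,
\[
N_\varphi(Y;t)=c^\pm\langle\varphi\rangle(1-p^{-2})\frac Yp+O_{\eps,r}\Bigl(\frac Y{pZ}+Z^AY^\eps E_r(Y)\Bigr).
\]
\end{proposition}

Discriminants of size $O(p)$ contribute $O(p)$. On the remaining range we take a smooth majorant and minorant of the cutoff, with a transition of length $Y/Z$, and decompose them dyadically. It is then enough to treat \eqref{unfold} for $Y\geq p$ and $W$ supported in $[1/2,4]$ with $W^{(i)}\ll_iZ^i$. Here $\xi=\varphi\Phi$, and $\Phi$ is the indicator function of $\Delta\equiv t\pmod p$. We write $B\prec B'$ for $B\ll Z^{O(1)}Y^{O(\eps)}B'$.

\subsection{Reducible forms}
Fix $g$ with $T\ll R^{1/3}$. We count the reducible forms in \eqref{primal} with $\Delta\equiv t$.

If $a=0$, then $\Delta=b^2(c^2-4bd)$, so $(b,c)$ determines $d$ modulo $p$. If $a\neq0$ and $d=0$, then $\Delta=c^2(b^2-4ac)$, so $(a,c)$ leaves at most two classes for $b$.

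If $ad\neq0$, write $f=(\alpha u+\beta v)(a'u^2+suv+d'v^2)$ over $\Zz$. The pair $(a,d)$ leaves $O(Y^\eps)$ choices for $\alpha,\beta,a',d'$, and then $s$ lies in an interval of length $O(R)$. We have
\[
\Delta=(s^2-4a'd')(a'\beta^2-s\alpha\beta+d'\alpha^2)^2 .
\]
Modulo $p$ this polynomial in $s$ is zero or non-constant, so it takes the value $t$ at most four times.

Altogether the number of these forms is
\begin{equation}\label{reducible}
\prec R^2+R^3T^3/p .
\end{equation}
At this cost we drop the condition of irreducibility.

\subsection{Poisson summation}
Put $\wh\Phi(y)=p^{-4}\sum_{f\in V(\Fp)}\Phi(f)e([f,y]/p)$. The following description is proved in \S\ref{fourierproof}.

\begin{proposition}\label{fourier}
We have $\wh\Phi(0)=(1-p^{-2})/p$. For $y\neq0$ with $\Delta(y)=0$, we have $\wh\Phi(y)\ll p^{-2}$ if $y$ has a triple root, and $\wh\Phi(y)\ll p^{-5/2}$ otherwise. For $\Delta(y)\neq0$,
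\[
\wh\Phi(y)=-p^{-5/2}K_t(\Delta(y))+O(p^{-3}),
\]
where $K_t$ is the trace function of an admissible sheaf of bounded conductor, and $K_t(0)=0$.
\end{proposition}

By Poisson summation and the Chinese remainder theorem,
\begin{equation}\label{poisson}
\sum_{f\in V_\Zz}\varphi(f)\Phi(f)\Psi\Bigl(\frac{g^{-1}f}R\Bigr)
=Y\sum_{y\in V_\Zz^*}\wh\varphi(\ov py)\,\wh\Phi(\ov my)\,\wh\Psi\Bigl(\frac{Rg^{-1}y}{mp}\Bigr).
\end{equation}
Here $\wh\varphi$ is the normalized transform modulo $m$, so $|\wh\varphi|\leq1$. The function $\wh\Psi(x)$ and its derivatives are $\ll_B(1+|x|/Z)^{-B}$ for every $B$. With negligible error we may therefore insert a smooth cutoff that restricts $y=(a,b,c,d)$ to
\begin{equation}\label{box}
|a|\leq ST^{-3},\quad |b|\leq ST^{-1},\quad |c|\leq ST,\quad |d|\leq ST^3,
\end{equation}
where $S=ZmY^\eps p/R$. We may assume $S\leq p$, since otherwise $Y\leq Z^{O(1)}$ and the required bound is trivial. Every side of the box is $\prec pT^3/R\prec p$.

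\section{The zero frequency and the degenerate frequencies}\label{degenerate}

\subsection{The frequency $y=0$}
This term of \eqref{poisson} is $\langle\varphi\rangle(1-p^{-2})Yp^{-1}\int\Psi$. Extending its integral from $T\ll R^{1/3}$ to all of $\mathfrak F$ costs $O(Y^{5/6}/p)$. By homogeneity, $\operatorname{vol}(\mathfrak F)\int\Psi$ is a constant multiple of $\int W$. That constant is Davenport's volume $c^\pm$ in \eqref{davenport}. This gives the main term.

\subsection{The frequencies bounded trivially}
We use Proposition \ref{fourier} in four cases.

(i) The number of $y\neq0$ divisible by $p$ is $\prec T^3/R$, since there are none unless $ST^3\geq p$. They contribute $\prec R^3T^3/p$.

(ii) Suppose that $y$ is non-zero modulo $p$ and has a triple root there. If $p\nmid a$, then $(a,b)$ determines $c$ and $d$ modulo $p$. If $p\mid a$, then $p$ divides $b$ and $c$, and $d\neq0$. So there are $\prec S^2+ST^3$ such $y$, and they contribute $\prec R^2+R^3T^3/p$.

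(iii) The other $y$ with $p\mid a$ have $(b,c)\neq(0,0)$. Their number is $\prec(1+S/T)S^2T^4$, and they contribute $\prec p^{-1/2}R^2T^4+p^{1/2}RT^3$.

(iv) For the remaining $y$ we replace $\wh\Phi(\ov my)$ by $-p^{-5/2}K_t(\ov m^4\Delta(y))$. There are $O(S^4)$ of them. As $p\nmid a$, the discriminant has degree $2$ in $d$ modulo $p$, so only $\prec S^3$ of them have $p\mid\Delta(y)$. The replacement therefore costs $\prec p+p^{1/2}R$.

We integrate these bounds and \eqref{reducible} against $T^{-3}dT$ over $T\ll R^{1/3}$. The result is
\[
\prec p+p^{1/2}Y^{1/3}+Y^{5/6}p^{-1}+Y^{1/2}+p^{-1/2}Y^{2/3}\ll E_r(Y),
\]
because the last two terms are weighted geometric means of the preceding two.

\section{The generic frequencies}

Let $\mc Q$ be the variety of polynomials of degree exactly $2$. Implied constants may now depend on $r$ and $C(\mc F)$. We need the following estimate, whose proof is in \S\ref{momentproof}.

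\begin{proposition}\label{moment}
Let $K$ be the trace function of an admissible sheaf $\mc F$, and let $L=\lceil p^{1/(2r)}\rceil$. For complex numbers $|\beta_x|\leq1$,
\[
\sum_{Q\in\mc Q(\Fp)}\Bigl|\sum_{1\leq x\leq L}\beta_xK(Q(x))\Bigr|^{6r}\ll p^{3/2}L^{6r}.
\]
\end{proposition}

\begin{proposition}\label{short}
Let $K$ be as above, $1\leq S\leq p$, $T\geq1$ and $p\nmid m$. Let $w_0$ be bounded by $1$ and $m$-periodic in $d$. Let $w_1$ be supported in \eqref{box} and smooth in $d$, with $|\partial_d^iw_1|\leq(ST^3)^{-i}$ for $0\leq i\leq2$. Then
\[
\mc S:=\sum_{y\in V_\Zz,\ p\nmid a}w_0(y)w_1(y)K(\Delta(y))\ll p^\eps m\,T^{5/(6r)}S^4\eta_r(S).
\]
\end{proposition}

The sum is empty unless $T^3\leq S$, and trivially $\mc S\ll S^4$. This suffices if $p$ is bounded or $S<L$. So we assume that $p$ is large and $J:=S/L\geq1$.

\subsection{Shifting the last coefficient}
For integers $j\in[J,2J]$ and $1\leq x\leq L$, replace $d$ by $d+mjx$, and average over $j$ and $x$. Note that $p\nmid j$. The weight $w_0$ is unchanged, and the new variable satisfies $|d|\leq3mST^3$. Fourier inversion in $d$ gives
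\[
w_1(a,b,c,d+mjx)=\frac1{mj}\int_\Rr\wh w_1\Bigl(a,b,c;\frac z{mj}\Bigr)e\Bigl(\frac{zd}{mj}\Bigr)e(zx)\,dz .
\]
Uniformly in $a,b,c,d,j,x$, the integrand divided by $mj$ is $\ll B(1+B|z|)^{-2}$, where $B=ST^3/(mJ)$. This majorant has integral $O(1)$. Hence
\begin{equation}\label{shifted}
\mc S\ll\frac1{JL}\sup_{z}\sum_{Q\in\mc Q(\Fp)}\nu(Q)\Bigl|\sum_{x\leq L}e(zx)K(Q(x))\Bigr|,
\end{equation}
where $\nu(Q)$ counts the $(a,b,c,d,j)$ with $\Delta(a,b,c,d+mjx)=Q(x)$ in $\Fp[x]$. Clearly
\begin{equation}\label{mass}
\sum_Q\nu(Q)\ll mS^4J .
\end{equation}

\subsection{Recovering the form from the quadratic}
\begin{lemma}\label{energy}
With $I=1+S^2/p$, we have $\sum_Q\nu(Q)^2\ll p^\eps m^2I^2T^5S^4J$.
\end{lemma}

\begin{proof}
By \eqref{syzygy},
\[
Q(x)=\frac{4P^3-(U+27a^2mjx)^2}{27a^2}.
\]
Write $\nu=\sum_{a,j}\nu_{a,j}$ according to the values of $a$ and $j$. The leading coefficient $-27m^2(aj)^2$ determines $aj$ modulo $p$ up to sign, and $0<|aj|\leq2S^2$. So for each $Q$ only $O(p^\eps I)$ pairs have $\nu_{a,j}(Q)\neq0$. By Cauchy's inequality,
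\begin{equation}\label{cauchy}
\sum_Q\nu(Q)^2\ll p^\eps I\sum_{a,j}\sum_Q\nu_{a,j}(Q)^2 .
\end{equation}

Now fix $a$, $j$ and $Q$. The critical value of $Q$ is $4P^3/(27a^2)$, which leaves at most three classes for $P$ modulo $p$. Since $|P|\leq4S^2$, the integer $P$ takes $O(I)$ values.

Let $s(a)^2$ be the largest square dividing $a$. The congruence $b^2\equiv P\pmod a$ has $O(p^\eps s(a))$ solutions, and $b$ determines $c$. As $|a|\leq S/T$, each $P$ gives $O(p^\eps s(a)S/(T|a|))$ pairs $(b,c)$.

The critical point of $Q$ then determines $U$, and so $d$, modulo $p$. This leaves $O(mT^3)$ values of $d$. Consequently
\[
\max_Q\nu_{a,j}(Q)\ll p^\eps mIST^2\frac{s(a)}{|a|},\qquad \sum_Q\nu_{a,j}(Q)\ll mS^3T^3 .
\]
Insert these in \eqref{cauchy} and use $\sum_{a\leq p}s(a)/a\ll(\log p)^2$.
\end{proof}

\subsection{Applying H\"older's inequality}
By Proposition \ref{moment}, the sum over $Q$ in \eqref{shifted} is
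\[
\ll\Bigl(\sum_Q\nu(Q)\Bigr)^{1-1/(3r)}\Bigl(\sum_Q\nu(Q)^2\Bigr)^{1/(6r)}\bigl(p^{3/2}L^{6r}\bigr)^{1/(6r)}.
\]
With \eqref{mass} and Lemma \ref{energy} this gives
\[
\mc S\ll p^\eps mS^4\Bigl(\frac{p^{3/2}I^2T^5}{S^4J}\Bigr)^{1/(6r)} .
\]
Since $J\asymp Sp^{-1/(2r)}$, Proposition \ref{short} follows. \qed

\section{Counting orders: end of the proof}

\subsection{Proof of Proposition \ref{count}}
After \S\ref{degenerate}, what remains of \eqref{poisson} is $-Yp^{-5/2}$ times a sum of the type in Proposition \ref{short}. Indeed, the frequencies with a triple root and $p\nmid a$ can be put back, because $K_t(0)=0$. We take $K(n)=K_t(\ov m^4n)$, and $w_0(y)=\wh\varphi(\ov py)$ extended by zero outside $V^*_\Zz$. For $w_1$ we take the truncated archimedean weight, divided by a constant multiple of $(ZY^\eps)^2$.

This remaining term is therefore $\prec p^{3/2}T^{5/12}\eta_r(p/R)$. Its integral against $T^{-3}dT$ is $\prec E_r(Y)$. \qed

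\subsection{Proof of Theorem \ref{orders}}
For $p\leq X^{1/2}$ we have
\begin{equation}\label{Ethree}
pE_3(X)\ll p^{125/54}X^{5/72}+p^{3/2}X^{1/3}+X^{5/6}.
\end{equation}
This is smaller than $X$ by a fixed power when $p\leq X^\theta$ with
\[
\theta<\frac{67}{72}\cdot\frac{54}{125}=\frac{201}{500}.
\]
Apply Proposition \ref{count} with $r=3$, $\varphi=1$, and $Z$ a sufficiently small power of $X$. \qed

\subsection{Proof of Theorem \ref{twists}}
We may suppose $p$ large, and use \eqref{unfold} with $\xi=K\circ\Delta$. The parametrization in \S3.1 shows that \eqref{primal} contains $O(Y^{3/4+\eps})$ reducible forms with $a\neq0$. This is within the claimed bound, as $Y\leq p^2$. After adding these forms, apply Proposition \ref{short} with $m=1$ and $S\asymp Y^{1/4}$, and integrate over $T$. \qed

\section{The sheaf-theoretic estimates}\label{geometry}

The inequalities in Propositions \ref{fourier} and \ref{moment} are trivial for bounded $p$, so in proving them we assume that $p$ is large.

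\subsection{The Fourier transform of a level set}\label{fourierproof}
The variety $\Delta=t$ is a homogeneous space of $\SL_2$ with finite stabilizers. By Lang's theorem it has $p^3-p$ points, for every $p\geq5$. This gives $\wh\Phi(0)$.

For a character $\chi$ of $\Fp^\times$, extended by $\chi(0)=0$, put
\[
I_\chi(y)=\sum_{f\in V(\Fp)}\chi(\Delta(f))e([f,y]/p),\qquad\text{so that}\qquad
\wh\Phi(y)=\frac1{p^4(p-1)}\sum_\chi\ov\chi(t)I_\chi(y).
\]
If $\gamma\in\GL_2(\Fp)$ acts by substitution, then
\[
I_\chi((\det\gamma)^{-3}\gamma y)=\chi(\det\gamma)^6I_\chi(y).
\]
Also $|I_\chi|$ is invariant under multiplication by scalars.

Under this twisted action, the multiples of $u^3$ are fixed by $\operatorname{diag}(z,1)$, and those of $u^2v$ by $\operatorname{diag}(z^{-2},z)$. So $I_\chi$ vanishes on singular forms unless $\chi^6=1$. For the remaining characters we use Parseval's inequality $\sum_y|I_\chi(y)|^2\leq p^8$. The function $|I_\chi|$ is constant on the $p^2-1$ forms with a triple root, on the $p^3-p$ forms with a double root, and on each non-singular orbit, which has $\gg p^4$ points. It is therefore $O(p^3)$, $O(p^{5/2})$ and $O(p^2)$ on these sets respectively. This proves the bounds at singular $y$.

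Let now $\Delta(y)\neq0$, and write $\tau(\chi)=p^{-1/2}\sum_{x\neq0}\chi(x)e(x/p)$. The $b$-function of $\Delta$ is proportional to $(s+1)^2(s+5/6)(s+7/6)$, and
\[
(z-1)^2(z^2-z+1)=\frac{(z-1)^3(z^6-1)}{(z^2-1)(z^3-1)} .
\]
The theorem of Denef and Gyoja \cite[Theorem A]{DG} therefore reads as follows. For $p$ large there is $\lambda\in\Fp^\times$ such that, for all $\chi$,
\begin{equation}\label{DG}
I_\chi(y)=\sigma(y)\,p^2\,\Gamma(\chi)\,\chi(\lambda/\Delta(y)),\qquad
\Gamma(\chi)=\frac{\tau(\chi)^3\tau(\chi^6)}{\tau(\chi^2)\tau(\chi^3)},
\end{equation}
with a sign $\sigma(y)$ independent of $\chi$.

To find the sign, take $\chi=1$. The singular forms fill $p+1$ planes, one for each multiple root, and these planes meet only at $0$. Each is its own orthogonal complement, so none is orthogonal to $y$. It follows that $I_1(y)=p$. Since $\Gamma(1)=1/p$, we get $\sigma(y)=1$.

We interpret $\Gamma$ by middle convolution on $\mathbf G_m$, as in \cite{K3}. Let $\mc L_\psi$ be the Artin--Schreier sheaf attached to $e(x/p)$, and let $M_i=[x\mapsto x^i]_*\mc L_\psi(1/2)[1]$. Each $M_i$ is pure of weight $0$ and invertible for convolution. Its Mellin transform is $-\tau(\chi^i)$. So
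\[
M=M_1^{*3}*M_6*M_2^{-1}*M_3^{-1}
\]
is defined over $\Fp$ and pure of weight $0$, with Mellin transform $\Gamma(\chi)$ whenever $\chi^6\neq1$.

Geometrically, $M_i[-1]$ is a multiplicative translate of the Kloosterman sheaf attached to all characters of order dividing $i$ \cite[5.6.2]{K1}. Cancelling characters, we find $M=\mc G(1/2)[1]$, where $\mc G$ is geometrically a multiplicative translate of
\[
\mathrm{Kl}(\psi;1,1,\rho,\ov\rho),\qquad \rho\text{ of order }6 .
\]
Thus $\mc G$ is lisse of rank $4$ on $\mathbf G_m$, pure of weight $0$, geometrically self-dual, and of bounded conductor.

The list $(1,1,\rho,\ov\rho)$ is not stable under multiplication by any non-trivial character. Hence $\mc G$ is not Kummer induced, and the identity component of its geometric monodromy group acts irreducibly \cite[\S\S8.9, 8.11]{K2}. The sixth power of a generator of local monodromy at $0$ is a transvection. This excludes an orthogonal pairing, and also excludes the symmetric cube of $\SL_2$. The group is therefore $\mathrm{Sp}_4$, and $\mc G$ is admissible.

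Let $K_{\mc G}$ be its trace function. By Deligne's theorem \cite{De}, $\sum_x\chi(x)K_{\mc G}(x)\ll p^{1/2}$ for every $\chi$. Mellin inversion gives
\[
K_{\mc G}(x)=-\frac{p^{1/2}}{p-1}\sum_{\chi^6\neq1}\Gamma(\chi)\ov\chi(x)+O(p^{-1/2}).
\]
Compare this with \eqref{DG}, using $I_\chi(y)\ll p^2$ when $\chi^6=1$. Proposition \ref{fourier} follows, with $K_t(n)=K_{\mc G}(tn/\lambda)$. \qed

\subsection{Quadratic pull-backs}
In this subsection we work over $\ov{\mathbf F}_p$, and identify sheaves that are isomorphic on a dense open set.

\begin{lemma}\label{aut}
Let $\mc H$ be irreducible on $\mathbf A^1$, of rank at least $2$ and conductor $O(1)$. For $p$ large, only $O(1)$ affine automorphisms $\phi$ satisfy $\phi^*\mc H\simeq\mc H$.
\end{lemma}

\begin{proof}
Take $\mc H$ to be a middle extension. Its Fourier transform $\wh{\mc H}$ has generic rank $n$ with $1\leq n\ll1$. If translation by $z\neq0$ preserves $\mc H$, then $\wh{\mc H}\otimes\mc L_{\psi(zx)}\simeq\wh{\mc H}$. Taking determinants gives $p\mid n$, which is impossible.

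The group in question thus contains no non-trivial translation. So it is abelian and has a fixed point, which we move to $0$. Suppose that it contains the $i$-th roots of unity, with $p\nmid i$. An invariant irreducible sheaf descends along a cyclic cover, so $\mc H\simeq[x\mapsto x^i]^*\mc H_0$ on $\mathbf G_m$ for some middle extension $\mc H_0$. Then
\[
\chi_c(\mathbf G_m,\mc H)=i\,\chi_c(\mathbf G_m,\mc H_0).
\]
If the right side vanished, $\mc H_0$ would be lisse and tame on $\mathbf G_m$, and hence of rank one. So $i\leq|\chi_c(\mathbf G_m,\mc H)|\ll1$. As $\ov{\mathbf F}{}_p^\times$ is a union of finite cyclic groups, the lemma follows.
\end{proof}

Let $\mc F$ be admissible, with geometric monodromy group $G$. Let $\mc A$ be the sheaf given by the adjoint representation of $G$. It is a summand of $\mc F\otimes\mc F^\vee$, so its conductor is bounded. Since $G$ is connected, pull-back by a quadratic $Q$ does not change the monodromy group. In particular $Q^*\mc A$ is irreducible, of rank at least $3$. Call $Q$ and $Q'$ \emph{equivalent} if $Q^*\mc A\simeq Q'^*\mc A$.

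\begin{lemma}\label{classes}
Every equivalence class has $O(1)$ elements.
\end{lemma}

\begin{proof}
If $Q'$ is equivalent to $Q$, the covering involution of $Q'$ preserves $Q^*\mc A$. By Lemma \ref{aut}, this involution has $O(1)$ possibilities.

Two members $Q',Q''$ of the class with the same involution satisfy $Q''=\phi\circ Q'$ with $\phi$ affine. Then $Q'^*(\phi^*\mc A)\simeq Q'^*\mc A$. So $\phi^*\mc A$ is either $\mc A$, or its twist by the quadratic character of the cover $Q'$. In each case Lemma \ref{aut} leaves $O(1)$ choices for $\phi$.
\end{proof}

For a finite extension $k/\Fp$, let $K_k$ be the trace function of $\mc F$ over $k$.

\begin{lemma}\label{products}
For all but $O(|k|^{3r})$ tuples $(Q_1,\dots,Q_{2r})\in\mc Q(k)^{2r}$,
\[
\Lambda(Q_1,\dots,Q_{2r}):=\sum_{x\in k}\prod_{i=1}^rK_k(Q_i(x))\ov{K_k(Q_{i+r}(x))}\ll|k|^{1/2}.
\]
\end{lemma}

\begin{proof}
This is the Goursat--Kolchin--Ribet argument \cite[\S1.8]{K2}. If every $Q_i$ is equivalent to another entry, then the tuple meets at most $r$ classes. By Lemma \ref{classes}, there are $O(|k|^{3r})$ such tuples.

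Suppose instead that some $Q_i$ is equivalent to no other entry. Let $H\subset G^{2r}$ be the geometric monodromy group of $\bigoplus_jQ_j^*\mc F$. It maps onto each factor. Its Lie algebra is therefore semisimple, and each projection is non-zero on exactly one simple ideal. Two projections with the same kernel give isomorphic adjoint representations of $H$, and hence equivalent quadratics. So the ideal belonging to $i$ is killed by all other projections, and $H$ contains the $i$-th copy of $G$.

The tensor product underlying $\Lambda$ then has no geometric coinvariants. Its conductor is bounded, so Deligne's theorem gives the estimate.
\end{proof}

\subsection{Proof of Proposition \ref{moment}}\label{momentproof}
We follow the method of \cite{Xu} and \cite[\S2]{FKMS}. For $\mathbf x\in k^{6r}$ put
\[
\Sigma_k(\mathbf x)=\sum_{Q\in\mc Q(k)}\prod_{i=1}^{3r}K_k(Q(x_i))\ov{K_k(Q(x_{i+3r}))}.
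\]
Since $L^{3r}\asymp p^{3/2}$, it suffices to show that
\begin{equation}\label{goal}
\sum_{\mathbf x\in\{1,\dots,L\}^{6r}}|\Sigma_{\Fp}(\mathbf x)|\ll L^{9r}.
\end{equation}
Exchanging the order of summation and using Lemma \ref{products}, we have for every $k$
\begin{equation}\label{swap}
\sum_{\mathbf x\in k^{6r}}|\Sigma_k(\mathbf x)|^{2r}=\sum_{Q_1,\dots,Q_{2r}}|\Lambda|^{6r}\ll|k|^{6r}|k|^{3r}+|k|^{3r}|k|^{6r}\ll|k|^{9r}.
\end{equation}

By the trace formula and \cite{De}, the $\Sigma_k$ are the trace functions of a complex on $\mathbf A^{6r}$ that is mixed of integral weights. Quantitative sheaf theory \cite[\S6]{QST} bounds its complexity. It also provides a partition of $\mathbf A^{6r}$ into $O(1)$ smooth connected strata of bounded degree, on which the cohomology sheaves are lisse of bounded rank. Let $\mc Y$ be a stratum with an $\Fp$-point. It is then geometrically connected.

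On $\mc Y$, write the alternating sum of the cohomology sheaves as $\sum_in_i[\mc V_i]$. Here the $n_i$ are non-zero integers, and the $\mc V_i$ are distinct, arithmetically irreducible and pure. If the sum is empty, $\mc Y$ contributes nothing. Otherwise let $w$ be the largest weight that occurs. Then $\Sigma_{\Fp}\ll p^{w/2}$ on $\mc Y(\Fp)$.

By Deligne's theorem and Schur's lemma, the quantity
\[
|k|^{-\dim\mc Y-w}\sum_{\mathbf x\in\mc Y(k)}|\Sigma_k(\mathbf x)|^2
\]
has Ces\`aro mean $\sum n_i^2\geq1$ as $[k:\Fp]\to\infty$, the sum being over the constituents of weight $w$. By H\"older's inequality, the left side of \eqref{swap} is then $\gg|k|^{\dim\mc Y+wr}$ for infinitely many $k$. Hence $\dim\mc Y\leq(9-w)r$.

As $\mc Y$ has bounded degree and $L\leq p$, it contains $O(L^{\dim\mc Y})$ of the points in \eqref{goal}. If $w\geq0$, their contribution is $\ll L^{(9-w)r}p^{w/2}\leq L^{9r}$. If $w<0$, it is $O(L^{6r})$. This proves \eqref{goal}. \qed

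\section{Cubic fields and class groups}

\subsection{The sieve}
We count two families at once: the maximal orders, and the maximal orders in which no prime is totally ramified. The second family consists of the orders with fundamental discriminant.

Each family is defined by one condition modulo $l^2$ for every prime $l$. By Davenport and Heilbronn (see \cite{BST}), the densities of these conditions are
\[
(1-l^{-2})(1-l^{-3})\qquad\text{and}\qquad(1-l^{-2})^2
\]
respectively. The condition at $p$ is automatic, since $p\nmid t$. For squarefree $q$, let $\varphi_q$ detect failure at every prime dividing $q$. As in \cite{BBP}, the count we want is
\[
\sum_{p\nmid q}\mu(q)N_{\varphi_q}(X;t).
\]

Let $N_0$ be a small power of $X$. For $q\leq N_0$ we apply Proposition \ref{count} with $r=3$ and $Z=N_0^3$, and use \eqref{Ethree}. Completing the sum over $q$ in the main term, we obtain
\[
\frac{C^\pm}{12\zeta(3)(1-p^{-3})}\,\frac Xp\qquad\text{and}\qquad\frac{C^\pm}{2\pi^2(1-p^{-2})}\,\frac Xp,
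\]
with a power saving for any $\theta<201/500$. An elementary sieve shows that the number of fundamental discriminants in the progression is $3X/(\pi^2p(1-p^{-2}))+O(X^{1/2})$. Since $h_3=1+2h$, we have found both main terms of Theorem \ref{fields}.

\subsection{Large square factors}
Write a discriminant as $n^2D$, with $D$ fundamental or equal to $1$, and put $h_3(1)=1$. If $\varphi_q\neq0$ on an order of this discriminant, then $q\mid n$.

We use two results of Datskovsky and Wright. The number of cubic fields of discriminant $n^2D$ is $O(n^\eps h_3(D))$ \cite[\S6]{DW2}. The orders of a cubic field $F$, counted by index, have generating series $\zeta_F(s)\zeta(2s)\zeta(3s-1)/\zeta_F(2s)$ \cite[\S6]{DW1}. Together these give
\[
h(n^2D)\ll n^\eps\kappa(n)h_3(D),
\]
where $\kappa(n)^3$ is the largest cube dividing $n$. So the terms $q>N_0$ contribute $O(X^\eps\mc T)$, where
\begin{equation}\label{tail}
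\mc T=\sum_{n>N_0}\kappa(n)\sum_{\substack{|D|\leq X/n^2\\ n^2D\equiv t\ (p)}}h_3(D).
\end{equation}
For any $Y\geq\max(p,X/n^2)$, Proposition \ref{count} with $Z=1$ bounds the inner sum by
\begin{equation}\label{upper}
\ll Y/p+Y^\eps E_2(Y).
\end{equation}

Put $E=p^{1/2}E_2(X/p)$. From the definition of $E_2$,
\[
pE\ll p^{21/8}X^{5/48}+p^{23/8}X^{1/48}+p^{5/3}X^{1/3}+X^{5/6}.
\]
For $\theta<47/138=1/3+1/138$, every term on the right is smaller than $X$ by a fixed power. Hence
\begin{equation}\label{small}
E\ll X^{1-\delta}/p\qquad\text{for some }\delta>0 .
\end{equation}

Split \eqref{tail} into dyadic ranges $n\asymp N$ and $\kappa(n)\asymp B$, where $N\gg N_0$ and $B\ll N^{1/3}$. The sum of $\kappa(n)$ over such a range is $O(N/B)$. We omit factors $X^\eps$ below.

\emph{The range $N\leq p^{1/2}$.} By \eqref{upper}, the contribution is $\ll X/(pN)+NE_2(X/N^2)$. The first two terms of $NE_2(X/N^2)$ increase with $N$, and the third is at most $X^{5/6}/p$. So the contribution is
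\[
\ll X/(pN)+E+X^{5/6}/p .
\]

\emph{The range $N\geq p$.} For given $D$, the congruence confines $n$ to at most two classes modulo $p$. Summing over $D$ by \eqref{davenport}, we see that any range contributes
\begin{equation}\label{switch}
\ll B\,(1+N/p)\,X/N^2 .
\end{equation}
For $N\geq p$ this is $\ll X/(pN^{2/3})$.

\emph{The range $p^{1/2}<N<p$.} Taking $Y\asymp X/p$ in \eqref{upper} gives the bound $(N/B)(Xp^{-2}+Ep^{-1/2})$. Its geometric mean with \eqref{switch} is
\[
\ll\frac X{pN^{1/2}}+\Bigl(\frac{XE}p\Bigr)^{1/2}.
\]

By \eqref{small} and $N\gg N_0$, each range saves a power of $X$ over $X/p$. This proves Theorem \ref{fields}. \qed

\subsection{A conditional improvement}\label{conditional}
If $h_3(D)\ll|D|^\eps$, then \eqref{tail} gives directly
\[
\mc T\ll X^\eps\sum_{N_0<n\leq X^{1/2}}\kappa(n)\Bigl(\frac X{n^2p}+1\Bigr)\ll X^\eps\Bigl(\frac X{pN_0}+X^{1/2}\Bigr).
\]
The only remaining restriction comes from the terms $q\leq N_0$. Under this hypothesis, Theorem \ref{fields} therefore holds for every $\theta<2/5+1/500$.

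\end{document}
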